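\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\head}[1]{\bigskip\centerline{\sc #1}\nopagebreak\bigskip}

\title{\bf On powers of approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\e>0$ there is an integer $k$ with the following property. If $A$ is a finite $K$-approximate subgroup of an arbitrary group, then for every $t$ the set $A^k$ contains the $t$-th power of a symmetric set with at least
$$\exp\big(-C_{\e,t}(\log K)^{1+\e}\big)|A|$$
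elements. The bound of Croot--Sisask and Sanders has the exponent $2$ in place of $1+\e$. We also show that, in non-abelian groups, the exponent $2$ is optimal for the almost-periods of convolutions of any fixed length.
\end{abstract}

\head{1. Introduction}

A basic problem in the theory of approximate groups is to find a large set with slowly growing powers inside a small power of a given set. Let $G$ be a group, let $K\ge 2$, and let $A\subseteq G$ be a finite set such that
\begin{equation}\label{tripling}
1\in A=A^{-1}\qquad\text{and}\qquad |A^3|\le K|A|.
\end{equation}
Every $K$-approximate group satisfies \eqref{tripling} with $K^2$ in place of $K$. One looks for a large symmetric set $S$ with
$$S^t\subseteq A^k,$$
where $k$ is fixed and $t$ may be much larger than $k$. Such a statement replaces Bogolyubov's lemma when no characters are available. It is closely related to Hrushovski's stabilizer theorem \cite{hr}, and it is one of the first steps in the structure theorem of Breuillard, Green and Tao \cite[Section 5]{bgt}. An explicit estimate was obtained by Sanders \cite{sa1}.

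\begin{theorem}[Sanders]
Suppose that $A$ satisfies \eqref{tripling}. Then for every $t\ge1$ there is a symmetric set $S$ with $S^t\subseteq A^4$ and
$$|S|\ge \exp\big(-K^{Ct}\big)|A|.$$
\end{theorem}

Croot and Sisask \cite{cs} introduced a sampling method which gave $\exp(-Ct^2K\log K)|A|$. Sanders \cite[Proposition 4.1]{sa2} then ran their method with high moments and reached a quasipolynomial bound.

\begin{theorem}[Croot--Sisask, Sanders]\label{old}
Suppose that $A$ satisfies \eqref{tripling}. Then for every $t\ge1$ there is a symmetric set $S$ with $S^t\subseteq A^4$ and
$$|S|\ge \exp\big(-Ct^2(\log K)^2\big)|A|.$$
\end{theorem}

Green \cite[Problem 29]{gr} asks whether $S^8\subseteq A^4$ can be achieved with $|S|\ge K^{-C}|A|$. To our knowledge, the exponent $2$ has not been lowered for general groups, even when $A^4$ is replaced by a higher fixed power and $t$ is arbitrary.

More structure is known in commutative groups. If $A\subseteq\F_2^n$ has density $1/K$, then $4A$ contains a subspace of codimension $O(\log^3K)$, by work of Fei \cite{fei} and of Hosseini, Kelley and Lovett \cite{hkl}. Codimension $O(\log^2K)$ was obtained for $8A$ in \cite{hkl}, and for $12A$ by Polcyn, Reiher and Schoen \cite{prs}. For the related covering problem, Gowers, Green, Manners and Tao \cite{ggmt} proved polynomial bounds in $\F_2^n$, and Raghavan \cite{ra} reached the exponent $1+\e$ in all abelian groups. All of these arguments use commutativity.

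We prove a nearly polynomial bound in every group.

\begin{theorem}\label{main}
For every $\e\in(0,1]$ there is an integer $k\le C\e^{-4}$ with the following property. Suppose that $A$ satisfies \eqref{tripling}. Then for every $t\ge 1$ there is a symmetric set $S$ containing the identity, with $S^t\subseteq A^k$ and
$$|S|\ge \exp\Big(-C\e^{-7}\big(t^2\log K+(\log K)^{1+\e}\big)\Big)|A|.$$
\end{theorem}

This falls short of Green's question in two respects: the exponent is $1+\e$ rather than $1$, and the power of $A$ depends on $\e$. The main ingredient is Proposition \ref{invariant}, which finds two subsets of a bounded power of $A$ that have a large overlap under many translations. In Section 7 we show that the exponent $2$ cannot be lowered merely by taking almost-periods of longer convolutions of $1_A$.

\head{2. Elementary properties of linked sets and notation}

The letters $C$ and $c$ denote positive absolute constants, not always the same, and $x\ll y$ means $x\le Cy$. Logarithms are to base $2$. From now on $A$ satisfies \eqref{tripling}, and we put $L=\log K\ge1$. We write $T^m$ for the product set and $T^{(m)}$ for the Cartesian power. Ruzsa's triangle inequality gives $|A||A^{m+1}|\le|A^m||A^3|$, so
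\begin{equation}\label{growth}
|A^m|\le K^{m-2}|A|\qquad (m\ge3).
\end{equation}

Norms of functions on $G$ are taken with respect to counting measure. We put $R_sf(x)=f(xs)$. Each $R_s$ is an isometry, and $R_sR_{s'}=R_{ss'}$. For $j\ge1$ let
$$h_j(x)=\PP_{a\in A}(xa\in A^j).$$
Observe that
\begin{equation}\label{renew}
h_j(x)>0\quad\Longrightarrow\quad x\in A^{j+1}\quad\Longrightarrow\quad h_{j+2}(x)=1.
\end{equation}

Let $0<\alpha<1$ and $\lambda>0$. We call a triple $(X,Z,W)$ of finite nonempty subsets of $G$ \emph{$(\alpha,\lambda)$-linked} if
\begin{equation}\label{linked}
|Xz\cap W|\ge 2^{-\alpha(1-\alpha)\lambda}|X|^{1-\alpha}|W|^{\alpha}\qquad\text{for every }z\in Z.
\end{equation}
Thus $\lambda$ bounds a normalized R\'enyi divergence between the uniform measures on $Xz$ and $W$. The property is preserved when $\lambda$ is increased.

Until the end of Section 6 we fix a positive integer $n$ and put
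$$\eta=\frac1{1000n}.$$
A triple is \emph{$\lambda$-linked} if it is $(\alpha,\lambda)$-linked for some $\alpha\in[\eta,\frac12-\eta]$.

\begin{lemma}\label{basic}
Let $(X,Z,W)$ be $(\alpha,\lambda)$-linked.
\begin{enumerate}
\item[(i)] We have $Z\subseteq X^{-1}W$, and every $z\in Z$ satisfies
$$|Xz\cap W|\ge2^{-\alpha\lambda}|X|\qquad\text{and}\qquad|Xz\cap W|\ge2^{-(1-\alpha)\lambda}|W|.$$
\item[(ii)] If $\eta\le\alpha\le1-\eta$, then $(X,Z,W)$ or $(W,Z^{-1},X)$ is $(1+5\eta^2)\lambda$-linked.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of \eqref{linked} is positive, which gives the inclusion. It is also at most $\min(|X|,|W|)$, so $|W|\ge2^{-\alpha\lambda}|X|$ and $|X|\ge2^{-(1-\alpha)\lambda}|W|$. Substituting these bounds into \eqref{linked} proves (i).

For (ii), suppose first that $|\alpha-\frac12|<\eta$. The quantity $|X|^{1-\alpha}|W|^\alpha$ is monotone in $\alpha$, so it does not increase when $\alpha$ is replaced by a suitable $\alpha'\in\{\frac12-\eta,\frac12+\eta\}$. Moreover
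$$\alpha(1-\alpha)\le\tfrac14\le(1+5\eta^2)\alpha'(1-\alpha').$$
Hence in all cases the triple is $(\alpha',(1+5\eta^2)\lambda)$-linked for some $\alpha'\in[\eta,1-\eta]$ with $|\alpha'-\frac12|\ge\eta$. If $\alpha'>\frac12$, we pass to $(W,Z^{-1},X)$, which replaces $\alpha'$ by $1-\alpha'$.
\end{proof}

\head{3. A sketch of the proof}

The two logarithms in Theorem \ref{old} have different origins. The method of Croot and Sisask takes about $L$ samples from $A$, and each sample costs a factor $K$ in the size of $S$. If $(X,Z,W)$ is $\lambda$-linked and we look for almost-periods among $ZZ^{-1}$, a sample from $X$ costs only $2^{O(\lambda)}$. The triple $(A,A,A^2)$ is $2L$-linked, and our task is to bring $\lambda$ down to a constant while keeping $D=\log(|A|/|Z|)$ nearly linear in $L$.

Look at the average size of $W\tau\cap W$ for $\tau=z_1^{-1}z_2$, where $z_1,z_2\in Z$. If it is noticeably larger than $2^{-\lambda/2}|W|$, then we can decrease $\lambda$ almost for free, by replacing $X$ with a level set of a convolution. Otherwise there are two natural new triples. In one, $Z$ is replaced by a fibre $Z\cap Z\tau^{-1}$, and in the other by a part of $Z^{-1}Z$. Up to small errors their parameters satisfy
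$$\lambda_1\le\lambda/2,\qquad \lambda_1\lambda_2\le\lambda^2,\qquad D_1+D_2\le2D.$$
It is essential that no constant factor is lost here, and this is why we allow $\alpha$ to vary in \eqref{linked}. By the strict concavity of the logarithm, one of the two triples has a smaller value of $\lambda D^n$. Consequently, reducing $\lambda$ from $L$ to a constant multiplies $D$ by only about $L^{1/n}$.

The iteration has about $\log L$ steps, and each passage to a level set could take us to a higher power of $A$. We prevent this by inserting a weight $h_j^\ell$, which keeps the new sets inside $A^{j+1}$ at the price of $2\ell$ additional samples from $A$. The exponent $\ell$ has to be divided by a constant at every step. Starting from $\ell\approx L^{1/n}$, we therefore need to increase $j$ only a bounded number of times.

Several of these devices have a history. Comparing a sumset with its fibres goes back to Katz and Koester \cite{kk}; see also \cite{sa1,sc1} and, in entropic form, \cite{ggmt}. Intersecting random translates is the dependent random choice of Gowers \cite{go}, called sifting by Kelley and Meka \cite{km}. In abelian groups, almost-periodicity has been applied to a model built from a convolution, in place of the original set, by Schoen \cite{sc2} and, with exponential weights, in \cite{hkl}.

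\head{4. A sampling lemma}

The result of this section is the argument of Croot and Sisask \cite{cs}, with the choice of moment made in \cite{sa2}. We use two samples instead of one, because only a part of $Xz$ is known to lie in $W$. We need the following standard form of the Marcinkiewicz--Zygmund inequality.

\begin{lemma}[Marcinkiewicz--Zygmund]\label{mz}
Let $\xi_1,\dots,\xi_m$ be independent, identically distributed, bounded random variables with mean zero. Then for every $p\ge2$
$$\E\Big|\frac1m\sum_{i=1}^m\xi_i\Big|^p\le(Cp/m)^{p/2}\,\E|\xi_1|^p.$$
\end{lemma}

\begin{lemma}\label{sampling}
Let $X,Z,W\subseteq G$ be finite nonempty sets, and let $0<\delta\le1$ and $p\ge2$. Suppose that $|AX^{-1}|\le2^p|A|$ and
$$|Xz\cap W|\ge\delta\max(|X|,|W|)\qquad\text{for every }z\in Z.$$
Then for every $t\ge1$ there is a symmetric set $S$ containing the identity such that
$$S^t\subseteq A^2X^{-1}X\qquad\text{and}\qquad|S|\ge\tfrac14\delta^{Ct^2p}|Z|.$$
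\end{lemma}

\begin{proof}
Put $F=AX^{-1}$. For a finite nonempty set $Y$ and for $\mathbf y\in G^{(m)}$ let
$$u_Y=\E_{y\in Y}1_{Fy},\qquad u_{\mathbf y}=\frac1m\sum_{i=1}^m1_{Fy_i}.$$
For each $x\in G$ we have $\E_{y\in Y}|1_{Fy}(x)-u_Y(x)|^p\le u_Y(x)$. Applying Lemma \ref{mz} and summing over $x$, we get
$$\E_{\mathbf y\in Y^{(m)}}\|u_{\mathbf y}-u_Y\|_p^p\le(Cp/m)^{p/2}|F|\le(4Cp/m)^{p/2}|A|.$$
Let $\sigma=|A|^{1/p}/(8t)$. By Markov's inequality there is an integer $m\ll t^2p$ such that, for every $Y$, at least half of the tuples $\mathbf y\in Y^{(m)}$ satisfy $\|u_{\mathbf y}-u_Y\|_p\le\sigma$.

Fix $z\in Z$ and take $Y=X\cap Wz^{-1}$. Let $\mathbf x,\mathbf y\in Y^{(m)}$ be two such tuples, and put $\mathbf w=(y_1z,\dots,y_mz)\in W^{(m)}$. Then $R_zu_{\mathbf w}=u_{\mathbf y}$, so
\begin{equation}\label{pair}
\|R_zu_{\mathbf w}-u_{\mathbf x}\|_p\le2\sigma.
\end{equation}
Thus, for each $z\in Z$, inequality \eqref{pair} holds for at least $\frac14\delta^{2m}|X|^m|W|^m$ pairs $(\mathbf x,\mathbf w)\in X^{(m)}\times W^{(m)}$. By averaging, a single pair satisfies \eqref{pair} for all $z$ in a set $T\subseteq Z$ with $|T|\ge\frac14\delta^{2m}|Z|$.

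Let $S=TT^{-1}$. For $z,z'\in T$ we have
$$\|R_{z'z^{-1}}u_{\mathbf x}-u_{\mathbf x}\|_p\le\|R_{z^{-1}}u_{\mathbf x}-u_{\mathbf w}\|_p+\|R_{z'}u_{\mathbf w}-u_{\mathbf x}\|_p\le4\sigma.$$
Hence $\|R_su_{\mathbf x}-u_{\mathbf x}\|_p\le4t\sigma<|A|^{1/p}$ for every $s\in S^t$. Since $A\subseteq Fx$ for all $x\in X$, the function $u_{\mathbf x}$ equals $1$ on $A$. Therefore $u_{\mathbf x}(as)>0$ for some $a\in A$. This means that $as\in FX$, so $s\in A^2X^{-1}X$.
\end{proof}

\head{5. The iterative lemma}

We now make the dichotomy of Section 3 precise.

\begin{lemma}\label{step}
Let $(X,Z,W)$ be $\lambda$-linked, where $\lambda\ge\eta^{-3}$. Let $j,\ell$ be positive integers, and suppose that
\begin{equation}\label{local}
h_j(x)^\ell\ge2^{-\eta^2\lambda}\qquad\text{for all }x\in X\cup W.
\end{equation}
Then one of the following holds.
\begin{enumerate}
\item There is a $\lambda_1$-linked triple $(X_1,Z_1,W_1)$ with $\lambda_1=(1-3\eta^2)\lambda$ and $|Z_1|\ge2^{-2\lambda}|Z|$.
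\item There are $\lambda_i$-linked triples $(X_i,Z_i,W_i)$, $i=1,2$, with
$$\tfrac15\lambda\le\lambda_1\le\tfrac35\lambda,\qquad\lambda_2\ge\lambda,\qquad\lambda_1\lambda_2\le(1+30\eta)\lambda^2,$$
and
$$|Z_1||Z_2|\ge2^{-3\lambda}K^{-6j\ell}|Z|^2.$$
\end{enumerate}
In both cases $h_j^\ell\ge2^{-\lambda}$ on each of the new sets $X_i$ and $W_i$.
\end{lemma}

\begin{proof}
Let $\alpha\in[\eta,\frac12-\eta]$ be as in \eqref{linked}. The lower bound on $\lambda$ implies that
\begin{equation}\label{large}
3\le\log(64\lambda)\le\eta^2\lambda.
\end{equation}
Put
$$g(x)=\PP_{z\in Z}(xz\in W),\qquad f=g\,h_j^\ell,\qquad\Phi=\sum_{x\in G}f(x)^2,\qquad\psi=\big(\tfrac12-5\eta^2\big)\lambda.$$
Then $0\le f\le g\le1$ and $\sum_xg(x)=|W|$.

\medskip
\noindent\emph{Case 1: $\Phi\ge2^{-\psi}|W|$.}
The points with $f(x)\le2^{-\lambda}$ contribute at most $2^{-\lambda}|W|\le\Phi/2$ to $\Phi$. The remaining points fall into at most $2\lambda$ dyadic classes. Hence there is $\theta\ge2^{-\lambda}$ such that the set $X'=\{x:\theta<f(x)\le2\theta\}$ satisfies
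$$4\theta^2|X'|\ge\frac{\Phi}{4\lambda}.$$
On $X'$ we have $h_j^\ell\ge f>2^{-\lambda}$. Furthermore,
$$\E_{z\in Z}|X'z\cap W|=\sum_{x\in X'}g(x)\ge\theta|X'|.$$
So the set $Z'$ of those $z\in Z$ with $|X'z\cap W|\ge\theta|X'|/2$ has at least $\theta|Z|/2\ge2^{-2\lambda}|Z|$ elements. For $z\in Z'$, by \eqref{large},
$$|X'z\cap W|\ge\Big(\frac{\Phi|X'|}{64\lambda}\Big)^{1/2}\ge2^{-(\psi+\eta^2\lambda)/2}|X'|^{1/2}|W|^{1/2}.$$
Thus $(X',Z',W)$ is $(\frac12,(1-8\eta^2)\lambda)$-linked, and Lemma \ref{basic}(ii) gives the first alternative.

\medskip
\noindent\emph{Case 2: $\Phi<2^{-\psi}|W|$.}
Choose a tuple $(z_1,z_2,a_1,\dots,a_{2\ell})$ uniformly from $Z^{(2)}\times A^{(2\ell)}$, and let
$$E=Wz_1^{-1}\cap Wz_2^{-1}\cap A^ja_1^{-1}\cap\dots\cap A^ja_{2\ell}^{-1}.$$
A point $x$ lies in $E$ with probability $f(x)^2$, so $\E|E|=\Phi$. Put $\Sigma=\E|E\cap X|$. By \eqref{local} and the Cauchy--Schwarz inequality,
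$$\Sigma=\sum_{x\in X}f(x)^2\ge2^{-2\eta^2\lambda}\,\frac{\big(\E_{z\in Z}|Xz\cap W|\big)^2}{|X|}.$$
We estimate the right side first by \eqref{linked} and then by the product of the two bounds in Lemma \ref{basic}(i). This gives
\begin{align}
\Sigma&\ge2^{-2\eta^2\lambda-2\alpha(1-\alpha)\lambda}|X|^{1-2\alpha}|W|^{2\alpha},\label{sigma1}\\
\Sigma&\ge2^{-(1+2\eta^2)\lambda}|W|.\label{sigma2}
\end{align}

Call a tuple \emph{good} if
\begin{equation}\label{good}
|E\cap X|\ge\frac\Sigma4\qquad\text{and}\qquad|E\cap X|\ge\frac{\Sigma|E|}{4\Phi}.
\end{equation}
For each of these two conditions, the tuples violating it contribute at most $\Sigma/4$ to $\E|E\cap X|$. Since $|E|\le|W|$, a tuple is good with probability at least $\Sigma/(2|W|)\ge2^{-2\lambda}$.

To a good tuple assign the least integer $r\ge0$ with $|E|\ge2^{-\psi-r}|W|$. By \eqref{sigma2} and \eqref{good},
$$\psi+r\le(1+2\eta^2)\lambda+3\le1.1\lambda,$$
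so $r$ takes at most $\lambda$ values. Let $\mathcal G$ be the set of good tuples with the most popular value of $r$, and for this value write $\psi+r=y\lambda$. Then
\begin{equation}\label{gsize}
|\mathcal G|\ge2^{-3\lambda}|Z|^2|A|^{2\ell}\qquad\text{and}\qquad\tfrac12-5\eta^2\le y\le1.1.
\end{equation}

For a tuple in $\mathcal G$ put $\omega=2^{y\lambda}|E|/|W|$, so that $\omega\ge1$. If $r=0$, then $\omega\le|E|/\Phi$, and if $r\ge1$, then $\omega<2$. In both cases \eqref{good} gives
$$|E\cap X|\ge\Sigma\omega/8\ge\Sigma\omega^{2\alpha}/8.$$
Together with \eqref{large} and \eqref{sigma1} this yields
\begin{equation}\label{narrow}
|E\cap X|\ge2^{-N}|X|^{1-2\alpha}|E|^{2\alpha},\qquad N=2\alpha(1-\alpha-y)\lambda+3\eta^2\lambda.
\end{equation}
We have $2\alpha(1-2\alpha)\ge\eta$, $\alpha/(1-2\alpha)\le1/(4\eta)$ and $1-2y\le10\eta^2$. Using also $1-y\le1/(4y)$, we obtain
\begin{equation}\label{sharp}
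\frac{N}{2\alpha(1-2\alpha)\lambda}\le1-y+\frac{\alpha(1-2y)}{1-2\alpha}+3\eta\le\frac1{4y}+6\eta.
\end{equation}
Put
$$\lambda'=\Big(\frac1{4y}+6\eta\Big)\lambda,\qquad\lambda''=4y\lambda.$$

We now construct the two triples. Map each tuple of $\mathcal G$ to
$$(\tau,b_1,\dots,b_{2\ell})=(z_1^{-1}z_2,\ z_1^{-1}a_1,\dots,z_1^{-1}a_{2\ell}),$$
and let $Z''$ be the set of all values of $\tau$ which occur. For $\tau\in Z''$ we have
$$|W\tau\cap W|=|Wz_1^{-1}\cap Wz_2^{-1}|\ge|E|\ge2^{-y\lambda}|W|,$$
so $(W,Z'',W)$ is $(\frac12,\lambda'')$-linked.

By \eqref{renew} and \eqref{local}, both $X$ and $W$ lie in $A^{j+1}$. By Lemma \ref{basic}(i), each $b_i$ therefore lies in $A^{2j+3}$, a set with at most $K^{3j}|A|$ elements by \eqref{growth}. Hence our map takes at most $|Z''|K^{6j\ell}|A|^{2\ell}$ values. Fix a value with the largest fibre, and let $Z'$ be the set of first coordinates $z_1$ of the tuples in this fibre. A tuple is determined by its image and by $z_1$, so \eqref{gsize} gives
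$$|Z'||Z''|\ge2^{-3\lambda}K^{-6j\ell}|Z|^2.$$
For all tuples in the fibre, the set $Ez_1$ is the same nonempty subset of $W$, namely
$$W'=W\cap W\tau^{-1}\cap A^jb_1^{-1}\cap\dots\cap A^jb_{2\ell}^{-1}.$$
Thus $|W'|=|E|$ and $|Xz_1\cap W'|=|X\cap E|$. By \eqref{narrow} and \eqref{sharp}, the triple $(X,Z',W')$ is $(2\alpha,\lambda')$-linked.

Finally, apply Lemma \ref{basic}(ii) to $(X,Z',W')$ and to $(W,Z'',W)$. We get triples with parameters $\lambda_1=(1+5\eta^2)\lambda'$ and $\lambda_2=(1+5\eta^2)\lambda''$. The range of $y$ in \eqref{gsize} gives the stated bounds on $\lambda_1$ and $\lambda_2$, as well as
$$\lambda_1\lambda_2=(1+5\eta^2)^2(1+24y\eta)\lambda^2\le(1+30\eta)\lambda^2.$$
The new sets $X_i,W_i$ are contained in $X\cup W$, so the bound on $h_j^\ell$ follows from \eqref{local}.
\end{proof}

\head{6. Proof of Theorem \ref{main}}

Repeated use of Lemma \ref{step} gives the following result.

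\begin{proposition}\label{invariant}
For every positive integer $n$ there is an integer $J\ll n^4$ with the following property. If $A$ satisfies \eqref{tripling}, then there are nonempty sets $X,W\subseteq A^{J+1}$ and a finite set $Z$ such that
$$|Z|\ge\exp\big(-Cn^7L^{1+2/n}\big)|A|$$
and
$$|Xz\cap W|\ge2^{-Cn^3}\max(|X|,|W|)\qquad\text{for every }z\in Z.$$
\end{proposition}

\begin{proof}
Put
$$Q=5\eta^{-2},\qquad J=\lceil3\eta^{-2}n\log Q\rceil,\qquad b=1+\Big\lfloor\frac{\log L}{n\log Q}\Big\rfloor,\qquad\Delta=24\eta^{-3}JL^{1+1/n}.$$
Then $Q$ is an integer, $J\ll n^4$ and $Q^{b-1}\le L^{1/n}$. For a $\lambda$-linked triple with $X,W\subseteq A^{J+1}$ define
$$D=\Delta+\log\frac{|A^{2J+2}|}{|Z|},\qquad\Pi=\lambda D^n.$$
Lemma \ref{basic}(i) shows that $D\ge\Delta$.

We start from $(A,A,A^2)$, which is $(\frac14,2L)$-linked. By \eqref{growth} it has $D\le\Delta+2JL\le(1+1/n)\Delta$, and therefore
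\begin{equation}\label{potential}
\Pi\le6L\Delta^n.
\end{equation}

\medskip
\noindent\emph{One step.} Suppose that a triple satisfies \eqref{potential} and the hypotheses of Lemma \ref{step}, with $j\le J$ and $\ell\le L^{1/n}$. We claim that one of the triples provided by the lemma has
\begin{equation}\label{decrement}
\Pi_i\le(1-\eta^2)\Pi.
\end{equation}
The new sets $X_i,W_i$ lie in $A^{j+1}$ by \eqref{renew}, so $D_i$ and $\Pi_i$ are defined. From \eqref{potential} we get $\lambda\le6L$, whence
$$3\lambda+6j\ell L\le\eta^3\Delta\le\eta^3D.$$
In the first alternative this gives $D_1\le(1+\eta^3)D$, and so
$$\Pi_1\le(1-3\eta^2)(1+\eta^3)^n\Pi\le(1-\eta^2)\Pi.$$
In the second alternative it gives $D_1+D_2\le(2+\eta^3)D$. If $D_1\le(1+\frac1{4n})D$, then
$$\Pi_1\le\tfrac35e^{1/4}\Pi\le\tfrac45\Pi.$$
Otherwise
$$D_1D_2\le\Big(1+\frac1{4n}\Big)\Big(1-\frac1{4n}+\eta^3\Big)D^2\le\Big(1-\frac1{20n^2}\Big)D^2,$$
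and consequently
$$\Pi_1\Pi_2\le(1+30\eta)e^{-1/(20n)}\Pi^2\le e^{-20\eta}\Pi^2.$$
This proves \eqref{decrement}. The chosen triple again satisfies \eqref{potential}, and its parameter is at least $\lambda/5$.

\medskip
\noindent\emph{The choice of $j$ and $\ell$.} We repeat this step until $\lambda<\eta^{-3}$, grouping the steps into phases of length $b$. In the $v$-th phase we use $j=2v+1$ and, successively,
$$\ell=Q^{b-1},\ Q^{b-2},\ \dots,\ 1.$$
Let us check \eqref{local}. At the beginning of a phase we have $h_j=1$ on $X\cup W$. For the first phase this holds because $X\cup W=A^2$, and for the later ones it follows from \eqref{renew}. Within a phase, a step with parameters $\lambda,\ell$ produces a triple with parameter $\lambda_i\ge\lambda/5$, and on $X_i\cup W_i$ we have
$$h_j^{\ell/Q}\ge2^{-\lambda/Q}\ge2^{-\eta^2\lambda_i}.$$
This is \eqref{local} for the next step.

It remains to check that $j$ never exceeds $J$. Suppose that $s$ steps have been made and that still $\lambda\ge\eta^{-3}$. Then
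$$6\Delta^n\le\Pi\le(1-\eta^2)^s\,6L\Delta^n,$$
so $s\le\eta^{-2}\log L$. The next step belongs to a phase with $v\le1+s/b\le1+\eta^{-2}n\log Q$, and hence uses $j=2v+1\le J$. By induction every step is legitimate, and the process terminates.

\medskip
The final triple has $X,W\subseteq A^{J+1}$ and $1\le\lambda<\eta^{-3}$. By \eqref{potential},
$$D\le(6L)^{1/n}\Delta\ll n^7L^{1+2/n}.$$
Since $|Z|\ge2^{-D}|A|$, this is the required bound on $|Z|$. The bound on the intersections follows from Lemma \ref{basic}(i).
\end{proof}

To deduce Theorem \ref{main}, take $n=\lceil2/\e\rceil$ and let $X,Z,W$ be given by Proposition \ref{invariant}. By \eqref{growth} we have $|AX^{-1}|\le|A^{J+2}|\le K^J|A|$. Hence Lemma \ref{sampling} applies with $p=JL$ and $\delta=2^{-Cn^3}$. It gives a symmetric set $S$ containing the identity with
$$S^t\subseteq A^2X^{-1}X\subseteq A^{2J+4}$$
and
$$\log\frac{|A|}{|S|}\ll n^7L^{1+2/n}+t^2n^3JL\ll\e^{-7}\big(L^{1+\e}+t^2L\big).$$
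The theorem follows with $k=2J+4\ll\e^{-4}$.\hfill$\blacksquare$

\head{7. Concluding remarks}

The constants in Theorem \ref{main} are polynomial in $1/\e$, so we may let $\e$ depend on $K$. For $K\ge4$, the choice $\e=1/\log\log K$ gives
$$S^t\subseteq A^k,\qquad k\ll(\log\log K)^4,\qquad|S|\ge K^{-Ct^2(\log\log K)^7}|A|.$$
We do not know whether a polynomial bound holds with a fixed $k$, nor whether the exponent in Theorem \ref{old} can be lowered for $A^4$ itself.

One might hope to avoid the auxiliary sets $X$ and $W$ and work directly with a long convolution of $\mu_A=1_A/|A|$. In $\F_2^n$, the obstruction found in \cite{hkl} for $k$-fold convolutions has the exponent $k/(k-1)$, which tends to $1$. Our last result shows that in general groups the exponent stays equal to $2$.

\begin{proposition}
Let $k\ge1$. For arbitrarily large $K$ there are a finite group $G$, a symmetric set $A\ni1$ with $|G|\le K|A|$, and a set $F\subseteq G$ such that the function $\Lambda=\mu_A^{*k}*1_F*\mu_A^{*k}$ satisfies
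\begin{equation}\label{period}
\|R_s\Lambda-\Lambda\|_\infty\le4^{-k}/8
\end{equation}
for at most $\exp(-c(\log K)^2)|G|$ elements $s\in G$.
\end{proposition}

\begin{proof}
Let $q=2^\nu+1$ with $\nu\ge2$, let $H=(\Z/q\Z)^2$, and let $\Gamma\subseteq H$ be the union of the two coordinate axes. Let $V=\F_2^H$, and let $G=V\rtimes H$ be the lamplighter group, with multiplication
$$(v,e)(v',e')=(v+v'(\cdot-e),\,e+e').$$
Fix a set $\Gamma\subseteq\Gamma'\subseteq H$ of size $4q-4-2\nu$, and put $A=A_0\cup A_1$, where
$$A_0=\{(v,0):v=0\text{ on }\Gamma'\},\qquad A_1=\{(v,e):e\notin\Gamma,\ v=0\text{ on }\Gamma\cup(\Gamma+e)\}.$$
Both sets are symmetric. Since $|\Gamma\cup(\Gamma+e)|=4q-4$ for each of the $2^{2\nu}$ elements $e\notin\Gamma$, we have $|A_0|=|A_1|$, and we may take $K=2^{4q}$. Let $\pi:H\to H$ be the projection onto the first axis, and let $F=\{(v,e):v(\pi e)=0\}$.

Let $g_i=(v_i,e_i)$, $1\le i\le2k$, be independent uniform elements of $A$. Put $d_i=e_1+\dots+e_i$ and $w=\pi d_{2k}$. For $s=(u,0)$ we have
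$$\Lambda(s)=\PP(g_1\cdots g_k\,s\,g_{k+1}\cdots g_{2k}\in F)=\PP\Big(u(w-d_k)+\sum_{i=1}^{2k}v_i(w-d_{i-1})=0\Big).$$
Given $e_1,\dots,e_{2k}$, the $v_i$ are independent and uniform on subspaces of $V$. So the last sum is either identically zero or uniform on $\F_2$. If $\mathcal E$ denotes the first of these events, then
$$\Lambda(1)-\Lambda(s)=\PP\big(\mathcal E\text{ holds and }u(w-d_k)=1\big).$$

With probability $4^{-k}$, the elements $g_k,g_{k+1}$ lie in $A_1$ and all the others lie in $A_0$. In that case $w-d_{i-1}\in\Gamma$ for $i\ne k+1$, and $w-d_k\in\Gamma+e_{k+1}$, so $\mathcal E$ holds. Moreover, $w-d_k$ has the first coordinate of $e_{k+1}$ and the second coordinate of $-e_k$, so it is uniform on $H\setminus\Gamma$. Hence
$$\Lambda(1)-\Lambda(s)\ge4^{-k}\beta(u),$$
where $\beta(u)$ is the proportion of points of $H\setminus\Gamma$ at which $u=1$.

If $s'$ and $s''$ satisfy \eqref{period} and lie in the same coset of $V$, then $s'^{-1}s''=(u,0)$ satisfies \eqref{period} with twice the error, and so $\beta(u)\le1/4$. By Hoeffding's inequality, at most $\exp(-(q-1)^2/8)|V|$ vectors $u$ have this property. Summing over the cosets of $V$ completes the proof, since $\log K=4q$.
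\end{proof}

\end{document}
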